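\documentclass[11pt,twoside]{amsart}
\usepackage{latexsym,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\covgon}{cov.gon}
\DeclareMathOperator{\conngon}{conn.gon}
\DeclareMathOperator{\uniirr}{uni.irr}
\DeclareMathOperator{\stabirr}{stab.irr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Specialization of the degree of irrationality]
{The v-number and specialization of the degree of irrationality}
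\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using the Cayley--Bacharach property of a finite set of points, we show that the degree of irrationality can increase under specialization in a smooth projective family. This settles a question that goes back to a problem of Bastianelli, De Poi, Ein, Lazarsfeld and Ullery. The increase occurs for canonically polarized varieties of every dimension $n\geq 2$, by a factor as close to $n$ as we wish. For surfaces we compute the degree of irrationality of every member of our families. In dimension at least $3$ we also give simply connected examples. The connecting gonality and the stable and unirational degrees of irrationality increase in the same families.
\end{abstract}

\maketitle

\section{Introduction}\label{intro-section}

Let $X$ be an irreducible complex projective variety of dimension $n\geq 1$. The {\it degree of irrationality\/} of $X$ is
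$$
\irr(X):=\min\{\deg(\varphi)\mid \varphi\colon X\dashrightarrow\PP^n\mbox{ is a dominant rational map}\}.
$$
It equals $1$ precisely when $X$ is rational, and for a curve it is the {\it gonality}. Four related birational invariants are in common use \cite{BDELU,primer}:
\begin{itemize}
\item the {\it covering gonality\/} $\covgon(X)$, the least $\delta$ such that a general point of $X$ lies on an irreducible curve of gonality at most $\delta$;
\item the {\it connecting gonality\/} $\conngon(X)$, the least $\delta$ such that two general points of $X$ lie on an irreducible curve of gonality at most $\delta$;
\item the {\it unirational degree\/} $\uniirr(X)$, the least value of $\irr(V)$ for a variety $V$ that dominates $X$;
\item the {\it stable degree\/} $\stabirr(X)$, the least value of $\irr(X\times\PP^m)$ for $m\geq 0$.
\end{itemize}
They satisfy
\begin{equation}\label{chain}
\covgon(X)\leq\conngon(X)\leq\uniirr(X)\leq\stabirr(X)\leq\irr(X),
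\end{equation}
where the second inequality comes from pulling back general lines to $V$.

By a {\it smooth family\/} we mean a smooth projective morphism $\mathcal{X}\rightarrow T$, with connected fibers $X_t$, onto a smooth connected curve with a marked point $0$. Bastianelli, De Poi, Ein, Lazarsfeld and Ullery asked how measures of irrationality vary in families \cite[Problem~4.7]{BDELU}. The basic case of their problem is the following question, recently recorded as open in \cite{Lee}.

\begin{question}\label{main-question}
Let $\mathcal{X}\rightarrow T$ be a smooth family with $\irr(X_t)\leq\delta$ for very general $t$. Does it follow that $\irr(X_0)\leq\delta$?
\end{question}

The answer is yes in a number of cases. For curves this is classical, and for $\delta=1$ it is the theorem of Kontsevich and Tschinkel \cite{KT}, which followed the work of Nicaise and Shinder on stable rationality \cite{NS}. Chen and Stapleton \cite{CS} showed that the least degree of a dominant rational map to a ruled variety can only drop under specialization. They deduced a positive answer for regular surfaces and for strict Calabi--Yau threefolds. The covering gonality can only drop as well \cite{GK}. A natural candidate for a counterexample was a product of two very general elliptic curves, because it is a limit of abelian surfaces with degree of irrationality $3$. However, Lee and, independently, Huang, Jiang and Yang proved that every such product also has degree of irrationality $3$ (see \cite{Lee}).

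Our aim is to show that Question~\ref{main-question} has a negative answer in every dimension $n\geq 2$. In fact, of the five invariants in Eq.~\eqref{chain}, only the covering gonality never increases under specialization.

We phrase our lower bound argument in the language of Cooper, Seceleanu, Toh\u{a}neanu, Vaz Pinto and Villarreal \cite{CSTVV}. They introduced the v-{\it number\/} of a graded ideal and showed that, for a finite set of points, it is the first degree in which the Reed--Muller-type code of the set has a word of weight one. Now the code obtained by evaluating the canonical forms of a smooth variety $X$ on a general fiber of a map $X\dashrightarrow\PP^n$ has no word of weight one. This is the Cayley--Bacharach property used in \cite{LP,BCD,BDELU}. When $X$ is a divisor in a projective bundle over a curve, we show that this code contains Reed--Muller-type codes of the fibers of the bundle, in a range of degrees that depends on the bundle. Comparing that range with the v-number gives a lower bound for $\irr(X)$. The key point is that the bound improves when a trivial bundle degenerates to a suitable unstable one.

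The choice of examples was guided by a theorem of Levinson, Stapleton and Ullery \cite[Theorem~A]{LSU}, by which the degree of irrationality of a very positive divisor is governed by the fibrations in curves of the ambient variety. Our proofs do not use that theorem.

The paper is arranged as follows. Section~\ref{prelim-section} collects the facts that we need on codes, vector bundles and families of curves. In Section~\ref{codes-section} we study evaluation codes on projective bundles (Theorem~\ref{subcode}) and bound the size of their Cayley--Bacharach sets (Corollary~\ref{cb-bound}).

In Section~\ref{specialization-section} we construct the families (Theorem~\ref{main}). For surfaces we obtain exact values on every fiber.

\medskip
\noindent{\bf Theorem~\ref{surfaces}.}{\it\ Let $e\geq 3$, $\alpha$, $\beta$ be integers such that
$$
\beta e/2+e^2-3e+1<\alpha<(\beta-1)(e-1).
$$
There is a smooth family of surfaces with ample canonical bundle such that
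\begin{align*}
\conngon(X_t)&=\irr(X_t)=\alpha\quad\mbox{for all }t\neq 0,\\
\conngon(X_0)&=\irr(X_0)=(\beta-1)(e-1).
\end{align*}}

For instance, the degree of irrationality can go from $15$ to $16$ (Example~\ref{first-example}). In higher dimension the increase can be much larger.

\medskip
\noindent{\bf Theorem~\ref{higher}.}{\it\ Each of the following occurs for some smooth family of $n$-dimensional varieties with ample canonical bundle, and for all $t\neq 0$.
\begin{itemize}
\item[\rm(a)] $\conngon(X_0)>(n-\epsilon)\irr(X_t)$, for any given $n\geq 2$ and $0<\epsilon<1$.
\item[\rm(b)] $\irr(X_t)=6n$ and $\conngon(X_0)\geq(n+1)\lfloor(n+3)/2\rfloor$, for any given $n\geq 9$.
\end{itemize}}
\medskip

These varieties map onto curves of positive genus. For surfaces this is unavoidable, by \cite{CS}. In Section~\ref{sc-section} we show that it can be avoided from dimension $3$ on.

\medskip
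\noindent{\bf Theorem~\ref{simply-connected}.}{\it\ Let $n\geq 3$ and $0<\epsilon<1$. There is a smooth family of simply connected $n$-dimensional varieties with ample canonical bundle such that $\conngon(X_0)>(2-\epsilon)\irr(X_t)$ for all $t\neq 0$.}
\medskip

Our general references are \cite{PAG} (for positivity and vector bundles), \cite{primer} (for measures of irrationality), and \cite{CSTVV} (for evaluation codes and the v-number).

\section{Preliminaries}\label{prelim-section}

This section fixes the notation and recalls some known results, in the form in which they will be applied. We work over $\mathbb{C}$. Finite sets of points are reduced and nonempty.

\medskip
\paragraph{\bf Evaluation codes and the v-number} Let $L$ be a line bundle on a projective variety $V$ and let $\Gamma\subset V$ be a finite set. The {\it evaluation code\/} $C_\Gamma(L)$ is the image of the map
$$
H^0(V,L)\longrightarrow\bigoplus_{p\in\Gamma}L|_p.
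$$
Its elements are called {\it words}, and the {\it weight\/} of a word is the number of its nonzero entries. We say that $\Gamma$ is {\it Cayley--Bacharach for\/} $L$ if $C_\Gamma(L)$ has no word of weight one. If $\Gamma\subset X\subset V$ and $\Gamma$ is Cayley--Bacharach for $L|_X$, then it is Cayley--Bacharach for $L$.

For a finite set $\mathbb{X}\subset\PP^r$, the code $C_\mathbb{X}(j):=C_\mathbb{X}(\OO(j))$ is the {\it Reed--Muller-type code\/} of degree $j$. The v-{\it number\/} ${\rm v}(\mathbb{X})$ is the least degree of a form that vanishes at all points of $\mathbb{X}$ except exactly one. Such forms are the separators of \cite{GKR}. If $|\mathbb{X}|\geq 2$, then ${\rm v}(\mathbb{X})$ is the v-number of the vanishing ideal of $\mathbb{X}$ \cite[Definition~4.1]{CSTVV}. For a single point our convention gives ${\rm v}(\mathbb{X})=0$.

\begin{lemma}{\rm(cf.\ \cite[Theorem~4.10, Corollary~5.6]{CSTVV})}\label{v-number}
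The code $C_\mathbb{X}(j)$ has a word of weight one if and only if $j\geq{\rm v}(\mathbb{X})$. Moreover ${\rm v}(\mathbb{X})\leq|\mathbb{X}|-1$.
\end{lemma}

\begin{proof}
A separator of $p$ remains one after multiplication by a linear form that is nonzero at $p$. To get a separator of degree $|\mathbb{X}|-1$, choose for each other point a linear form vanishing there and not at $p$, and take the product.
\end{proof}

\paragraph{\bf Curves and vector bundles} For a vector bundle $E$ we write $\pi\colon\PP(E)\rightarrow W$ for the bundle of one-dimensional quotients over the base $W$. Thus $\pi_*\OO(j)=\Sym^jE$ for $j\geq 0$. If the base is a smooth projective curve, $\mu^-(E)$ denotes the least slope $\deg(Q)/{\rm rank}(Q)$ of a nonzero quotient bundle $Q$ of $E$.

\begin{lemma}{\rm(\cite{Butler}, \cite[Section~6.4]{PAG})}\label{slopes}
Let $E$, $E'$ be vector bundles and let $N$ be a line bundle on a smooth projective curve of genus $g$.
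\begin{itemize}
\item[\rm(a)] $\mu^-(E\oplus E')=\min\{\mu^-(E),\mu^-(E')\}$.
\item[\rm(b)] $\mu^-(\Sym^jE\otimes N)=j\mu^-(E)+\deg(N)$ for $j\geq 0$. If $j\geq 1$ and this number is positive, then $\OO(j)\otimes\pi^*N$ is ample on $\PP(E)$.
\item[\rm(c)] If $\mu^-(E)>2g-2$, then $H^1(E)=0$. If $\mu^-(E)>2g-1$, then $E$ is globally generated.
\end{itemize}
\end{lemma}

\begin{theorem}\label{curves}
Let $C$ be a smooth projective curve of genus $g$ and gonality $\gamma$.
\begin{itemize}
\item[\rm(a)] {\rm(M. Noether, see \cite{BCD})} If $C$ is a plane curve of degree $e\geq 3$, then $\gamma=e-1$.
\item[\rm(b)] \cite[Exercise~4.12]{Laz} If $C\subset\PP^n$ is a complete intersection of $n-1$ hypersurfaces of degree $a\geq 2$, then $\gamma\geq(a-1)a^{n-2}$.
\item[\rm(c)] \cite[Chapter~V]{ACGH} One has $\gamma\leq\lfloor(g+3)/2\rfloor$, with equality if $C$ is general.
\item[\rm(d)] \cite[Theorem~1.2]{Butler} If $g\geq 2$ and $M$ is a line bundle of degree at least $2g$, then the kernel of the surjection $H^0(M)\otimes\OO_C\rightarrow M$ is semistable.
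\end{itemize}
\end{theorem}

\paragraph{\bf Covering families} Recall that if a curve $D$ dominates a curve $D'$, then the gonality of $D'$ is at most that of $D$. Part (a) of the next lemma is the argument of \cite[Section~1]{BDELU}. We include the proof in order to keep track of a fibration.

\begin{lemma}\label{covering}
Let $\pi\colon X\rightarrow W$ be a surjective morphism of smooth projective varieties with $\dim(W)\geq 1$, and let $U\subset X$ be a dense open set. Assume that a general point of $X$ lies on an irreducible curve of gonality at most $\delta$ that is not contracted by $\pi$. Then there is a finite set $\Gamma\subset U$ such that:
\begin{itemize}
\item[\rm(a)] $|\Gamma|\leq\delta$ and $\Gamma$ is Cayley--Bacharach for $\omega_X$;
\item[\rm(b)] all fibers of $\Gamma\rightarrow\pi(\Gamma)$ have the same cardinality;
\item[\rm(c)] $|\pi(\Gamma)|\geq\covgon(W)$.
\end{itemize}
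The assumption holds for $\delta=\conngon(X)$.
\end{lemma}

\begin{proof}
The last assertion is clear, because two general points of $X$ have different images in $W$.

The curves in the assumption are parametrized by countably many varieties, so the curves in one of these families cover a dense subset of $X$. After normalizing, shrinking and cutting down the base, we get a smooth projective family of curves $\mathcal{D}\rightarrow B$ over a smooth variety, and a dominant generically finite morphism $f\colon\mathcal{D}\rightarrow X$. A very general member $D$ is birational to $f(D)$, is not contracted by $\pi f$, and has a map $\varphi\colon D\rightarrow\PP^1$ of degree at most $\delta$. Take a general $y\in\mathbb{C}\subset\PP^1$ and set $\Gamma=f(\varphi^{-1}(y))$. The fiber $\varphi^{-1}(y)$ is reduced, $f$ maps it injectively into $U$, and $f$ is \'etale at its points.

(a) The natural map $f^*\omega_X|_D\rightarrow\omega_\mathcal{D}|_D\simeq\omega_D$ is an isomorphism at the points of $\varphi^{-1}(y)$. A word of weight one in $C_\Gamma(\omega_X)$ would therefore give a regular form $\eta$ on $D$ that is nonzero at exactly one of these points. Then $\eta/(\varphi-y)$ would have a single pole, of order one, contrary to the residue theorem.

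(b) Let $D'$ be the image of $(\varphi,\pi f)\colon D\rightarrow\PP^1\times W$. Let $k$ and $s$ be the degrees of $D\rightarrow D'$ and $D'\rightarrow\PP^1$. Since $y$ is general, $\pi(\Gamma)$ has $s$ points, and each has $k$ preimages in $\Gamma$.

(c) The curve $\pi f(D)$ is dominated by $D'$, so its gonality is at most $s$. It contains a very general point of $W$. The curves in $W$ of gonality less than $\covgon(W)$ lie in a countable union of proper closed subsets. Hence $s\geq\covgon(W)$.
\end{proof}

\section{Evaluation codes on projective bundles}\label{codes-section}

In this section we compare an evaluation code on a projective bundle with the Reed--Muller-type codes of its fibers. Throughout, $C$ is a smooth projective curve of genus $g\geq 1$ and gonality $\gamma$. For a finite set $\Gamma\subset\PP(E)$ and $c\in\pi(\Gamma)$, we set $\Gamma_c:=\Gamma\cap\pi^{-1}(c)$.

A line subbundle $N\subset E$ defines a section $w$ of $\OO(1)\otimes\pi^*N^{-1}$. Its zero divisor $Z=\PP(E/N)$ meets each fiber of $\pi$ in a hyperplane. Away from $Z$, multiplication by $w$ allows us to trade degree along the fibers for degree on the base.

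\begin{theorem}\label{subcode}
Let $E$ be a vector bundle on $C$, let $N\subset E$ be a line subbundle, and let $A$ be a line bundle of degree $\alpha$. Let $\Gamma\subset\PP(E)\setminus Z$ be a finite set and let $0\leq j\leq q$ be integers such that
\begin{equation}\label{range}
|\pi(\Gamma)|<\alpha+(q-j)\deg(N)+j\mu^-(E).
\end{equation}
Set $L=\OO(q)\otimes\pi^*(\omega_C\otimes A)$. Then, up to a rescaling of the coordinates,
$$
\bigoplus_{c\in\pi(\Gamma)}C_{\Gamma_c}(j)\subset C_\Gamma(L).
$$
In particular, if $\Gamma$ is Cayley--Bacharach for $L$, then ${\rm v}(\Gamma_c)>j$ for all $c\in\pi(\Gamma)$.
\end{theorem}

\begin{proof}
Set $G=\Sym^jE\otimes N^{q-j}\otimes\omega_C\otimes A$, and let $\Delta$ be the reduced divisor with support $\pi(\Gamma)$. By Lemma~\ref{slopes}(b) and Eq.~\eqref{range}, $\mu^-(G(-\Delta))>2g-2$. Hence $H^1(G(-\Delta))=0$ and the map
$$
H^0(C,G)\longrightarrow\bigoplus_{c\in\pi(\Gamma)}G|_c
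$$
is onto. Up to a scalar, $G|_c$ is the space of forms of degree $j$ on $\pi^{-1}(c)$. Thus any choice of such forms, one for each $c\in\pi(\Gamma)$, comes from a section $F$ of $\OO(j)\otimes\pi^*(N^{q-j}\otimes\omega_C\otimes A)$. Then $w^{q-j}F$ is a section of $L$. Since $w$ has no zero on $\Gamma$, this proves the inclusion. The last assertion follows from Lemma~\ref{v-number}.
\end{proof}

We will apply this result to the two bundles $\OO_C^{r+1}$ and $K\oplus M$ attached to an exact sequence
\begin{equation}\label{sequence}
0\longrightarrow K\longrightarrow\OO_C^{r+1}\longrightarrow M\longrightarrow 0,
\end{equation}
where $r\geq 2$ and $M$ is a line bundle of degree $e>0$. For $E=\OO_C^{r+1}$ we take $N$ to be the first summand, and for $E=K\oplus M$ we take $N=M$. This fixes the divisor $Z$ in both cases.

\begin{definition}\label{admissible}
Set $\mu:=\max\{1,-\mu^-(K)\}$. A pair of integers $(\alpha,\beta)$ is called {\it admissible\/} for the sequence \eqref{sequence} if
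$$
\beta\geq r+2\quad\mbox{and}\quad\alpha>\beta\mu+2g-1.
$$
\end{definition}

\begin{corollary}\label{cb-bound}
Let $(\alpha,\beta)$ be admissible, let $\deg(A)=\alpha$, and set $q=\beta-r-1$. Let $\Gamma\subset\PP(E)\setminus Z$ be Cayley--Bacharach for $\OO(q)\otimes\pi^*(\omega_C\otimes A)$. Assume that all the sets $\Gamma_c$ have the same cardinality $k$, and that $k\leq q+1$.
\begin{itemize}
\item[\rm(a)] If $E=\OO_C^{r+1}$, then $|\Gamma|\geq\alpha$.
\item[\rm(b)] If $E=K\oplus M$, then $|\Gamma|\geq(q+2)\gamma$.
\end{itemize}
\end{corollary}

\begin{proof}
Set $s=|\pi(\Gamma)|$ and $j=k-1$. Then $0\leq j\leq q$, and ${\rm v}(\Gamma_c)\leq j$ by Lemma~\ref{v-number}. So Theorem~\ref{subcode} gives
$$
s\geq\alpha+(q-j)\deg(N)+j\mu^-(E).
$$

(a) Here $\deg(N)=\mu^-(E)=0$. Thus $|\Gamma|\geq s\geq\alpha$.

(b) Here $\deg(N)=e$ and $\mu^-(E)\geq-\mu$, so $s\geq\alpha-q\mu+(q-j)e$. As $M$ is globally generated of positive degree, $e\geq\gamma$. As $K$ has rank $r$ and degree $-e$, one has $r\mu\geq e$. Also $2g\geq\gamma$, by Theorem~\ref{curves}(c). Using $\mu\geq 1$, we get
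$$
\alpha-q\mu>(r+1)\mu+2g-1\geq e+2g\geq 2\gamma.
$$
Hence $s\geq(q-j+2)\gamma$, and
$$
|\Gamma|=ks\geq(j+1)(q-j+2)\gamma=\big(q+2+j(q-j+1)\big)\gamma\geq(q+2)\gamma.\qedhere
$$
\end{proof}

For large $\beta$ we may take $\alpha$ close to $\beta\mu$, whereas the bound in (b) is close to $\beta\gamma$. We therefore look for sequences with $\mu<\gamma$. The next lemma provides them. Its proof is a standard argument for kernel bundles (cf.\ \cite{Butler}).

\begin{lemma}\label{kernel}
If the $r+1$ sections of $M$ in the sequence \eqref{sequence} are linearly independent, then
$$
e/r\leq-\mu^-(K)\leq\max\{e/r,\,e-\gamma\}.
$$
\end{lemma}

\begin{proof}
The slope of $K$ is $-e/r$. Let $Q=K/K'$ be a quotient bundle with $0\neq K'\neq K$. The dual of $K'$ is a quotient of $\OO_C^{r+1}$, so it is globally generated. If it had degree zero it would be trivial, which is impossible because $H^0(K)=0$. Its determinant is thus a globally generated line bundle of positive degree, and so $-\deg(K')\geq\gamma$. Hence $\deg(Q)\geq\gamma-e$. Since $\gamma-e\leq 0$, the slope of $Q$ is also at least $\gamma-e$.
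\end{proof}

\section{Specialization of the degree of irrationality}\label{specialization-section}

In this section we answer Question~\ref{main-question}, by letting a divisor in $C\times\PP^n$ specialize to a smooth divisor in $\PP(K\oplus M)$.

\subsection{Divisors in a family of projective bundles}
We use the familiar degeneration of an extension to a direct sum. It is stated over an arbitrary base, as this will be needed in Section~\ref{sc-section}.

\begin{lemma}\label{family}
Let $0\rightarrow K\rightarrow\OO_W^{r+1}\rightarrow M\rightarrow 0$ be an exact sequence on a smooth projective variety $W$, with $M$ a line bundle, and set $P_0=\PP(K\oplus M)$. Let $A$ be a line bundle on $W$, let $\beta\geq 1$, and let $X_0\in|\OO(\beta)\otimes\pi^*A|$ be a smooth connected divisor in $P_0$. Assume that $H^1(P_0,\OO(\beta)\otimes\pi^*A)=0$.

Then $X_0$ is the fiber over $0$ of a smooth family whose other fibers are divisors of class $\OO(\beta)\otimes\pi^*A$ in $P_1=W\times\PP^r$. The canonical bundle of each fiber is the restriction of
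\begin{equation}\label{adjunction}
L=\OO(\beta-r-1)\otimes\pi^*(\omega_W\otimes A).
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi\in{\rm Ext}^1(M,K)$ be the class of the sequence and let $t$ be the coordinate on $\mathbb{A}^1$. On $W\times\mathbb{A}^1$, let $\mathcal{E}$ be the extension of the pullback of $M$ by the pullback of $K$ with class $t\xi$. Its restriction $E_t$ to $W\times\{t\}$ is $K\oplus M$ for $t=0$, and is isomorphic to $\OO_W^{r+1}$ for $t\neq 0$.

By the vanishing of $H^1$ and the theorem on cohomology and base change, the equation of $X_0$ extends to a section of $\OO(\beta)\otimes\pi^*A$ on $\PP(\mathcal{E})$ over an open neighborhood $T$ of $0$. Its zero divisor $\mathcal{X}$ is smooth over $T$ along $X_0$. Since $\mathcal{X}\rightarrow T$ is projective, it becomes smooth after shrinking $T$, and then all fibers are connected. Finally $\det(E_t)$ is trivial for all $t$, so Eq.~\eqref{adjunction} is the adjunction formula.
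\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $C$ be a smooth projective curve of genus $g\geq 1$ and gonality $\gamma$. Let $(\alpha,\beta)$ be admissible for a sequence \eqref{sequence} with $r=n\geq 2$, and assume that $\alpha<(\beta-n+1)\gamma$. Then there is a smooth family of $n$-dimensional varieties with ample canonical bundle such that:
\begin{itemize}
\item[\rm(a)] $\conngon(X_t)=\irr(X_t)=\alpha$ for all $t\neq 0$;
\item[\rm(b)] $(\beta-n+1)\gamma\leq\conngon(X_0)\leq\irr(X_0)\leq(\beta-1)\gamma$.
\end{itemize}
\end{theorem}

\begin{proof}
Fix a line bundle $A$ of degree $\alpha$ and set $q=\beta-n-1\geq 1$.

{\it The family.} There is a decomposition
$$
\Sym^\beta(K\oplus M)\otimes A=\bigoplus_{i=0}^{\beta}G_i,\qquad G_i=\Sym^iK\otimes M^{\beta-i}\otimes A.
$$
Since $\mu^-(G_i)\geq\alpha-\beta\mu>2g-1$, each $G_i$ is globally generated and has $H^1(G_i)=0$. Choose general sections $f_i\in H^0(G_i)$ for $1\leq i\leq\beta$, and let $X_0\subset P_0=\PP(K\oplus M)$ be the divisor
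$$
f_1+\cdots+f_\beta=0.
$$
The open set $P_0\setminus Z$ is the total space of the rank $n$ vector bundle $K^\vee\otimes M$, and $f_i$ is homogeneous of degree $i$ on its fibers. Let $\Sigma$ be the zero section.

As $G_\beta$ is globally generated, the linear system in which $X_0$ moves has base locus $\Sigma$. So $X_0$ is smooth away from $\Sigma$, by Bertini's theorem. The bundle $G_1$ is globally generated of rank $n\geq 2$ on a curve, so $f_1$ vanishes nowhere on $C$. Hence $X_0$ is also smooth along $\Sigma$. It is ample by Lemma~\ref{slopes}(b), and therefore connected.

Lemma~\ref{family} now gives a smooth family with special fiber $X_0$ and with $X_t\subset C\times\PP^n$ for $t\neq 0$. For all $t$, the bundle $\omega_{X_t}$ is the restriction of $L=\OO(q)\otimes\pi^*(\omega_C\otimes A)$, which is ample by Lemma~\ref{slopes}(b).

{\it Upper bounds.} For $t\neq 0$, the divisor $X_t$ has degree $\alpha$ on the curves $C\times\{p\}$. Thus the projection $X_t\rightarrow\PP^n$ has degree $\alpha$, and $\irr(X_t)\leq\alpha$.

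Since $f_1$ and $f_\beta$ are nonzero, a general line through the origin in a general fiber of $K^\vee\otimes M$ meets $X_0$ in $\beta-1$ points other than the origin. So projection from $\Sigma$ is a map $X_0\dashrightarrow\PP(K)$ of degree $\beta-1$. The variety $\PP(K)$ is birational to $C\times\PP^{n-1}$, which has a map of degree $\gamma$ to the rational variety $\PP^1\times\PP^{n-1}$. Hence $\irr(X_0)\leq(\beta-1)\gamma$.

{\it Lower bounds.} Let $t\in T$ be arbitrary. The irreducible divisors $X_t$ and $Z$ have degrees $\beta>1$ and $1$ on the fibers of $\pi$, so $U=X_t\setminus Z$ is dense in $X_t$. Apply Lemma~\ref{covering} to $X_t\rightarrow C$. We get a set $\Gamma\subset U$ that is Cayley--Bacharach for $L$, consists of $k$ points in each of $s\geq\gamma$ fibers of $\pi$, and satisfies $|\Gamma|\leq\conngon(X_t)$.

If $k\geq q+2$, then $|\Gamma|\geq(q+2)\gamma>\alpha$. If $k\leq q+1$, then Corollary~\ref{cb-bound} gives $|\Gamma|\geq\alpha$ for $t\neq 0$, and $|\Gamma|\geq(q+2)\gamma$ for $t=0$. In either case
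$$
\conngon(X_t)\geq\alpha\ \mbox{ for }t\neq 0,\qquad\conngon(X_0)\geq(q+2)\gamma.
$$
Since $q+2=\beta-n+1$, the theorem follows from Eq.~\eqref{chain}.
\end{proof}

\subsection{Surfaces}
For $n=2$ the two bounds in Theorem~\ref{main}(b) coincide.

\begin{theorem}\label{surfaces}
Let $e\geq 3$, $\alpha$, $\beta$ be integers such that
$$
\beta e/2+e^2-3e+1<\alpha<(\beta-1)(e-1).
$$
There is a smooth family of surfaces with ample canonical bundle such that
\begin{align*}
\conngon(X_t)&=\irr(X_t)=\alpha\quad\mbox{for all }t\neq 0,\\
\conngon(X_0)&=\irr(X_0)=(\beta-1)(e-1).
\end{align*}
\end{theorem}

\begin{proof}
Let $C\subset\PP^2$ be a smooth curve of degree $e$, and take the sequence \eqref{sequence} given by the three coordinates, with $M=\OO_C(1)$. Then $2g-1=e^2-3e+1$, and $\gamma=e-1$ by Theorem~\ref{curves}(a). Lemma~\ref{kernel} gives $\mu=e/2$. Comparing the two outer terms of the hypothesis, we get $\beta>2e\geq 6$. Thus $(\alpha,\beta)$ is admissible and Theorem~\ref{main} applies.
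\end{proof}

\begin{example}\label{first-example}
Take $e=3$, $\alpha=15$ and $\beta=9$, so that $C$ is an elliptic curve. For $t\neq 0$ the surface $X_t\subset C\times\PP^2$ has bidegree $(15,9)$, and
$$
\irr(X_t)=15,\qquad\irr(X_0)=16.
$$
The lower bound for $X_0$ can be read off directly from Theorem~\ref{subcode}. Suppose that a Cayley--Bacharach set for $\omega_{X_0}$ avoids $Z$ and has $k$ points in each of $s\geq 2$ fibers. If $k\leq 7$, then $s\geq 33-9(k-1)/2$, and so $ks\geq 33$. If $k\geq 8$, then $ks\geq 16$.
\end{example}

\begin{corollary}\label{every-delta}
For every $\delta\geq 17$ there is a smooth family of surfaces with $\irr(X_t)=\delta<\irr(X_0)$ for all $t\neq 0$. As $\delta\rightarrow\infty$, the families can be chosen so that $\irr(X_0)\geq 2\delta-O(\delta^{2/3})$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{surfaces} with $\alpha=\delta$. For the first assertion take $e=3$ and $\beta=\lfloor\delta/2\rfloor+2$, and note that $3\beta/2+1<\delta<2\beta-2$. For the second take $e=\lfloor\delta^{1/3}\rfloor$ and $\beta=\lfloor 2(\delta-e^2)/e\rfloor$. Then $\beta e/2+e^2\leq\delta$ and
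$$
(\beta-1)(e-1)\geq 2(\delta-e^2-e)(1-1/e)=2\delta-O(\delta^{2/3}).\qedhere
$$
\end{proof}

\begin{remark}
One can see what becomes of the maps $X_t\rightarrow\PP^2$ in Theorem~\ref{surfaces}. The preimages of lines are cut out by sections of $\OO(1)$. Since $H^0(K\oplus M)=H^0(M)$, their limits consist of the fixed curve $Z\cap X_0$ and $e$ fibers of $X_0\rightarrow C$. So the moving part of the limit net maps $X_0$ onto the plane curve $C$. There is no conflict with \cite{CS}, because $X_0$ has a map of degree $\beta-1<\alpha$ to a ruled surface, namely $\PP(K)$. That surface is not rational.
\end{remark}

\subsection{Higher dimensions}
The quotient $\gamma/\mu$ can be made larger by using curves in projective spaces of higher dimension.

\begin{theorem}\label{higher}
Each of the following occurs for some smooth family of $n$-dimensional varieties with ample canonical bundle, and for all $t\neq 0$.
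\begin{itemize}
\item[\rm(a)] $\conngon(X_0)>(n-\epsilon)\irr(X_t)$, for any given $n\geq 2$ and $0<\epsilon<1$.
\item[\rm(b)] $\irr(X_t)=6n$ and $\conngon(X_0)\geq(n+1)\lfloor(n+3)/2\rfloor$, for any given $n\geq 9$.
\end{itemize}
\end{theorem}

\begin{proof}
(a) Choose an integer $a>n/\epsilon$. Let $C\subset\PP^n$ be a smooth complete intersection of $n-1$ hypersurfaces of degree $a$. As $a\geq 3$, the curve $C$ is nondegenerate and has positive genus. Take the sequence \eqref{sequence} given by the coordinates, so that $e=a^{n-1}$. By Theorem~\ref{curves}(b), $e-\gamma\leq e/a\leq e/n$. Hence $\mu=e/n$, by Lemma~\ref{kernel}. For $\beta\geq n+2$ set $\alpha=\lceil\beta\mu\rceil+2g$. The pair $(\alpha,\beta)$ is admissible, and
$$
\lim_{\beta\rightarrow\infty}\frac{(\beta-n+1)\gamma}{\alpha}=\frac{n\gamma}{e}\geq n-\frac{n}{a}>n-\epsilon>1.
$$
The assertion follows from Theorem~\ref{main} with $\beta$ large.

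(b) Let $C$ be a general curve of genus $n$ and let $M$ be a line bundle of degree $2n$. Then $M$ is globally generated and $h^0(M)=n+1$. Take the sequence \eqref{sequence} given by a basis of $H^0(M)$. By Theorem~\ref{curves}(c) and (d), $\gamma=\lfloor(n+3)/2\rfloor$ and $\mu=2$. The pair $(\alpha,\beta)=(6n,2n)$ is admissible, and $6n<(n+1)\gamma$ for $n\geq 9$. So Theorem~\ref{main} applies.
\end{proof}

\section{Simply connected varieties}\label{sc-section}

In this section we let the plane curve of Theorem~\ref{surfaces} move in a family whose total space is simply connected.

\begin{lemma}\label{base}
Let $e\geq 4$ and let $W\subset\PP^1\times\PP^2$ be a general surface of bidegree $(e-1,e)$. Let $\rho\colon W\rightarrow\PP^1$ be the projection.
\begin{itemize}
\item[\rm(a)] $W$ is smooth and simply connected, and $\covgon(W)\geq e-1$.
\item[\rm(b)] Every fiber $W_b$ of $\rho$ is an integral plane curve of gonality at least $e-2$.
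\end{itemize}
\end{lemma}

\begin{proof}
(a) The first two properties follow from the theorems of Bertini and Lefschetz. By adjunction $\omega_W=\OO_W(e-3,e-3)$. Applying Lemma~\ref{v-number} in the Segre embedding, we see that a Cayley--Bacharach set for $\omega_W$ has at least $e-1$ points. Now use Lemma~\ref{covering}(a) for the identity map of $W$.

(b) The plane curves of degree $e$ that are neither smooth nor irreducible with a single node lie in a closed subset of codimension at least $2$ in $|\OO_{\PP^2}(e)|$. The surface $W$ corresponds to a general morphism $\PP^1\rightarrow|\OO_{\PP^2}(e)|$ of degree $e-1$, whose image misses that subset. The smooth fibers have gonality $e-1$. For a nodal fiber, fix a line through the node. The product of its equation with any form of degree $e-4$ is an adjoint form, so it defines a regular differential on the normalization. By Lemma~\ref{v-number}, a Cayley--Bacharach set for the canonical bundle that avoids this line has at least $e-2$ points. We conclude again by Lemma~\ref{covering}(a).
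\end{proof}

\begin{theorem}\label{simply-connected}
Let $n\geq 3$ and $0<\epsilon<1$. There is a smooth family of simply connected $n$-dimensional varieties with ample canonical bundle such that $\conngon(X_0)>(2-\epsilon)\irr(X_t)$ for all $t\neq 0$.
\end{theorem}

\begin{proof}
Choose an integer $e\geq 4$ and a rational number $\lambda>1/2$ such that
$$
\frac{e-1}{\lambda e}>2-\epsilon.
$$
Let $W$ be as in Lemma~\ref{base}, and set $r=n-1\geq 2$ and $M=\OO_W(0,1)$. Define $\OO_W^{r+1}\rightarrow M$ by the three coordinates of $\PP^2$ followed by $r-2$ zeros. Its kernel has the form $K=K_1\oplus\OO_W^{r-2}$, with $K_1$ of rank $2$. By Lemmas~\ref{kernel} and \ref{base}(b), the pullback of $K$ to the normalization of any fiber $W_b$ has $\mu^-=-e/2$. Set $P_0=\PP(K\oplus M)$ and $P_1=W\times\PP^r$. On each of them define the divisor $Z$ as in Section~\ref{codes-section}, and write $\tau=\rho\pi$ for the map to $\PP^1$.

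{\it Choice of $\beta$.} Let $\beta\geq r+2$ be such that $a=\lambda\beta$ is an integer, and set
$$
\alpha=ae,\qquad q=\beta-r-1,\qquad m=(q+2)(e-1).
$$
Ampleness on a fiber of $\tau$ can be tested after normalizing $W_b$. As $\lambda>1/2$, Lemma~\ref{slopes}(b) shows that the line bundles
$$
H=\OO(\beta)\otimes\pi^*M^a\quad\mbox{and}\quad L'=\OO(q)\otimes\pi^*(\omega_W\otimes M^a)
$$
are $\tau$-ample on $P_0$. As $\beta$ varies, $H$ runs through powers of a fixed line bundle. So we can fix $\beta$ large enough that:
\begin{itemize}
\item on $P_0$ the bundle $H$ is $\tau$-very ample, and $R^1\tau_*H=0$;
\item $(\alpha,\beta)$ is admissible for the restriction of our sequence to any smooth $W_b$;
\item $m>(2-\epsilon)\alpha$.
\end{itemize}

{\it Choice of $A$.} Let $B\subset\PP^1$ be a dense open set over which $\rho$ is smooth and, on $P_0$, the formation of $\tau_*L'$ commutes with base change. Choose $\ell_0$ such that $(\tau_*L')(\ell_0)$ is globally generated. Set $A=\OO_W(\ell,a)$, where $\ell\geq\ell_0+m$ is so large that, on $P_0$, the bundle
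$$
\OO(\beta)\otimes\pi^*A=H\otimes\tau^*\OO(\ell)
$$
is very ample with vanishing $H^1$, and $L=L'\otimes\tau^*\OO(\ell)$ is ample. Multiplying sections of $(\tau_*L')(\ell_0)$ by binary forms of degree $\ell-\ell_0$, we obtain the following property of $P_0$.
\begin{itemize}
\item[$(*)$] For $b\in B$, every section of $L$ on $\tau^{-1}(b)$ extends to a global section that vanishes on any $m$ other prescribed fibers of $\tau$.
\end{itemize}

{\it The family.} Let $X_0$ be a general member of $|\OO(\beta)\otimes\pi^*A|$ on $P_0$. It is smooth and connected of dimension $n$. It is simply connected by the Lefschetz theorem, because $P_0$ is a projective bundle over $W$. Lemma~\ref{family} gives a smooth family with special fiber $X_0$, and $\omega_{X_0}=L|_{X_0}$ is ample. All fibers are diffeomorphic, hence simply connected. After shrinking $T$, they all have ample canonical bundle. For $t\neq 0$, the map
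$$
X_t\subset W\times\PP^r\longrightarrow\PP^1\times\PP^r
$$
has degree $\deg(A|_{W_b})=\alpha$. Thus $\irr(X_t)\leq\alpha$.

{\it The lower bound.} It remains to show that $\conngon(X_0)\geq m$. Suppose not. Apply Lemma~\ref{covering} to $X_0\rightarrow W$ and $U=(X_0\cap\tau^{-1}(B))\setminus Z$. We get a set $\Gamma\subset U$ with $|\Gamma|<m$ that is Cayley--Bacharach for $L$ and has $k$ points in each of $s$ fibers of $\pi$. By Lemma~\ref{base}(a), $s\geq e-1$. Hence $k\leq q+1$.

Pick $b\in\tau(\Gamma)$ and set $\Gamma'=\Gamma\cap\tau^{-1}(b)$. By $(*)$, a word of weight one on $\Gamma'$ would extend by zero to a word of $C_\Gamma(L)$. So $\Gamma'$ is Cayley--Bacharach for
$$
L|_{\tau^{-1}(b)}\simeq\OO(q)\otimes\pi^*(\omega_{W_b}\otimes A|_{W_b}).
$$
The curve $W_b$ is smooth of gonality $e-1$, and every fiber of $\pi$ that meets $\Gamma'$ contains exactly $k$ of its points. Corollary~\ref{cb-bound}(b) gives $|\Gamma'|\geq(q+2)(e-1)=m$, a contradiction.
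\end{proof}

\begin{remark}
Two quantitative questions remain open. We do not know the least $\delta$ for which Question~\ref{main-question} has a negative answer; it is at least $2$ by \cite{KT} and at most $15$ by Example~\ref{first-example}. Nor do we know whether, in a fixed dimension $n$, the ratio of $\irr(X_0)$ to the degree of irrationality of the very general fiber is bounded. By Theorem~\ref{higher}(a), any such bound is at least $n$.
\end{remark}

\end{document}
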